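\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\step}[1]{\medskip\noindent\framebox{\bf Step #1.}\hspace{5pt}}

\newtheorem*{thm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{quest}{Question}

\begin{document}

\title{Moments of the analytic rank of twists by primes and other sifted sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
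We prove unconditionally that the analytic rank of the quadratic twists of an
elliptic curve $E/\Q$ by primes has a bounded exponential moment, with a
limiting bound that does not depend on $E$. The same holds for twists by any
set of integers defined by a sieve of bounded dimension. The method bounds the
number of all zeros near the central point, on or off the critical line. Up to
the values of the constants, this removes the Riemann hypothesis from Wong's
estimates for ranks and low-lying zeros, and carries them to families of density
zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N_E$. Write $E_D$ for its twist by
a square-free integer $D$, and $\ran(E_D)$ for the order of $L(E_D,s)$ at $s=1$.
Goldfeld \cite{goldfeld} conjectured that $\ran(E_D)$ has mean $1/2$. Assuming
the generalized Riemann hypothesis (GRH) he bounded the mean by $3.25$, and
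Heath-Brown \cite{hb} lowered this to $1.5$. Under the same hypothesis, Wong
\cite{wong} (see also \cite{mw}) bounded every moment. He deduced that large
ranks, and large clusters of low-lying zeros, are exponentially rare.

Without GRH, Perelli and Pomyka\l a \cite{pp} showed that the mean over
$|D|\le X$ is $o(\log X)$. Much more is now known. Smith \cite{smith1,smith2}
proved that almost all twists have $2^\infty$-Selmer corank at most $1$. Two
recent preprints of OpenAI \cite{oai1,oai2} prove a $2$-converse theorem, deduce
that the analytic ranks $0$ and $1$ each have density $1/2$, and show that the
mean is $1/2$.

These results concern the full family, and they leave open the twists by primes.
Smith's method needs $D$ to have many prime factors, and the exceptional
proportion $\exp(-c(\log\log\log X)^{1/2})$ in \cite[Remark 1.3]{smith1} is far
larger than the density of the primes. A $2$-descent bounds the Mordell--Weil
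rank of $E_p$ independently of $p$, so the Birch--Swinnerton-Dyer conjecture
predicts that $\ran(E_p)$ is bounded. But the converse theorems give no upper
bound once the corank exceeds $1$. As far as we know, the mean of $\ran(E_p)$ had
not been bounded unconditionally. We bound all of its moments, and the argument
applies to any family cut out by a sieve.

Fix an integer $\kappa\ge1$. For each prime $p\le\sqrt X$ choose
$\Omega_p\subset\Z/p\Z$ with $|\Omega_p|\le\min(\kappa,p-1)$. We call
$$
\cS=\{D\text{ square-free}:\ |D|\le X,\ D\bmod p\notin\Omega_p
\text{ for all }p\le\sqrt X\}
$$
a \textit{sifted set of dimension $\kappa$}, and we put
$$
V=X\prod_{p\le\sqrt X}\Bigl(1-\frac{|\Omega_p|}{p}\Bigr).
$$
The upper bound sieve gives $\#\cS\ll_\kappa V$, and
$V\gg_\kappa X(\log X)^{-\kappa}$. Let $n_D(r)$ be the number of zeros of
$L(E_D,s)$ in the disc $|s-1|\le r$, with multiplicity.

\begin{thm}
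There is an absolute constant $c>0$ with the following property. Let $E/\Q$ be
any elliptic curve, let $X\ge X_0(E,\kappa)$, and let $\cS$ be any sifted set of
dimension $\kappa$. Then for $1\le R\le\log X$,
$$
\#\Bigl\{D\in\cS:\ n_D\Bigl(\frac{R}{12\log X}\Bigr)\ge R\Bigr\}
\ll_\kappa e^{-cR}\,V.
$$
The implied constant does not depend on $E$.
\end{thm}

The range of $R$ is long enough to control every moment at once.

\begin{cor}\label{cor:moments}
There is an absolute constant $c_1>0$ such that, with $X$ and $\cS$ as above,
$$
\sum_{D\in\cS}e^{c_1\ran(E_D)}\ll_\kappa V.
$$
Hence $\sum_{D\in\cS}\ran(E_D)^m\ll_\kappa m!\,c_1^{-m}\,V$, uniformly in
$m\ge1$.
\end{cor}

Up to a factor exponential in $m$, this is the size of the conditional bound in
\cite{wong}, which is stated for the full family and for $m=o(\log\log\log X)$.
Sieving out the class $0$ gives the application we have chiefly in mind.

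\begin{cor}\label{cor:primes}
There is an absolute constant $C$ such that, for every $E/\Q$ and either sign,
$$
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}e^{c_1\ran(E_{\pm p})}\le C.
$$
The mean of $e^{c_1\ran(E_D)}$ is also bounded when $D$ runs through the
square-free integers of any one of the following kinds:
\begin{itemize}
\item[(i)] shifted primes $p+a$, with $a\ne0$ fixed;
\item[(ii)] sums of two squares;
\item[(iii)] integers with a fixed number of prime factors.
\end{itemize}
So in each of these families, if $f(x)\to\infty$, then $\ran(E_D)\le f(|D|)$ for
almost all $D$.
\end{cor}

In such a family, large ranks cannot affect any moment unless they occur with
positive upper density.

\begin{cor}\label{cor:density}
Take one of the families in Corollary \ref{cor:primes}, or the family of all
square-free $D$. If $\ran(E_D)\le1$ for almost all of its members, then for every
$m\ge1$ the mean of $\ran(E_D)^m$ differs by $o(1)$ from the proportion of
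members with root number $-1$.
\end{cor}

For the full family the hypothesis is the density theorem of \cite{oai1}, and the
case $m=1$ of the conclusion is \cite{oai2}. Neither preprint is used in our
proofs.

\begin{remark}
We do not prove Goldfeld's conjecture for prime twists. The constant $C$ is large
and $c_1$ is small, so our bound for the mean is numerically much weaker than
what GRH gives for the full family.
\end{remark}

\begin{quest}
Is $\ran(E_p)\le1$ for almost all primes $p$? By Corollary \ref{cor:density},
this would determine every moment.
\end{quest}

We turn to low-lying zeros. The model of Katz and Sarnak \cite{ks} places the
$j$-th zero at a distance of order $j/\log|D|$ from $s=1$. Under GRH,
\cite[Corollary 4]{wong} shows that it is exponentially unlikely to lie within
a fixed small multiple of $1/\log|D|$. The next result needs no hypothesis and
has the predicted order in $j$. List the zeros $\rho_{D,1},\rho_{D,2},\dots$ of
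$L(E_D,s)$ by increasing distance from $1$.

\begin{cor}\label{cor:zeros}
Let $X$ and $\cS$ be as in the Main Theorem, and let $J\ge1$. For all but
$O_\kappa(e^{-cJ}V)$ of the $D\in\cS$, we have
$$
|\rho_{D,j}-1|>\frac{j}{12\log X}\qquad\text{for every }J\le j\le\log X.
$$
\end{cor}

Here is the idea of the proof. Sums that represent $L(E_D,s)$ near $s=1$ have
length about $X$. That is exactly the length up to which mean values over $D$ can
be estimated, so there seems to be no room for a mollifier or for sieve weights.
However, if there are many zeros near $s=1$, we can divide by them. This gives an
identity whose weight vanishes to high order at the end of the sum
(\S\ref{sec:formula}). The terms of size about $X^{1-\eta}$ then carry a factor
$\eta^k$, with $k$ as large as we like. For these terms we can afford a mollifier
and a sieve of length $X^{\theta\eta}$, with $\theta$ small. Each loses only a
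fixed power of $1/\eta$, and the factor $\eta^k$ pays for both.

\begin{remark}
Several ingredients are borrowed. Exponential decay of analytic ranks without GRH
was proved in the level aspect by Heath-Brown and Michel \cite{hbm}. Mollified
derivatives of high order were used there by Kowalski, Michel and VanderKam
\cite{kmv}. For quadratic twists the closest work is \cite{oai2}, and we claim no
priority for controlling large ranks in the full family through high-order
vanishing and mollifiers of varying length. The Poisson summation in
\S\ref{sec:poisson} follows \cite{sound,sy}. The induction in \S\ref{sec:second}
is the prime-square inflation of X.~Li \cite{li}, in a less precise form that is
uniform in an auxiliary character. The smooth sieve weights are handled as in
\cite[Appendix D]{gt}. What we add is a sieve whose level changes with the scale,
and a mean value that is uniform in the weight, so that the weight may depend on
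the zeros.
\end{remark}

\section{A substitute for the explicit formula}\label{sec:formula}

Write $L(E,s+\frac12)=\sum\lambda(n)n^{-s}$, and let $\mu_E$ be the Dirichlet
inverse of $\lambda$. Both are bounded by the divisor function $\tau$. For
$d\in\Z$ and $n\ge1$, let $\chi_d(n)=(\frac dn)$ be the Kronecker symbol. As a
function of $d$, the value $\chi_d(p)$ has mean zero and period $p$ (period $8$
if $p=2$).

We first simplify the family. We may empty $\Omega_p$ for $p\le2\kappa+2$, since
this multiplies $V$ by $O_\kappa(1)$. We may discard $|D|\le X^{2/3}$, provided
that $c\le1/4$. Write $D=D_0d$ with $D_0=\pm\gcd(D,2N_E)$ and $d\equiv1\pmod4$.
Then $E_D$ is the twist by $d$ of one of finitely many curves $E_{D_0}$.

Let $p>2\kappa+2$. If $p\nmid N_E$, then $d$ avoids $D_0^{-1}\Omega_p$. If
$p\mid N_E$ and $p\nmid D_0$, then $d$ avoids $D_0^{-1}\Omega_p\cup\{0\}$. The
case $p\mid D_0$ occurs only if $0\notin\Omega_p$, and it shortens the range of
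$d$ by a factor $p$. So when the sieve bounds are summed over $D_0$, a prime
$p\mid N_E$ contributes
$$
1-\frac{|\Omega_p\cup\{0\}|}{p}+\frac{1_{0\notin\Omega_p}}{p}
=1-\frac{|\Omega_p|}{p}.
$$
Finally, split $d$ into ranges $X'/2<|d|\le X'$ with $\sqrt X\le X'\le X$.
Dropping the primes above $\sqrt{X'}$ from the sieve costs a factor
$O_\kappa(1)$. After renaming $X'$, $E_{D_0}$ and $\kappa+1$, it suffices to prove
the Main Theorem for $R\le2\log X$, assuming $|\Omega_p|\le\min(\kappa,p/2)$, and
with $\cS$ replaced by the set of its members $d$ satisfying
\begin{equation}\label{reduced}
d\equiv1\ (\mathrm{mod}\ 4),\qquad (d,N_E)=1,\qquad X/2<|d|\le X.
\end{equation}
We keep these conventions except in \S\ref{sec:cor}. Since $\#\cS\ll_\kappa V$, we
may also take $R$ large in terms of $\kappa$.

Put
$$
\cL=\log X,\qquad u=R/6,\qquad \sigma=u/\cL\le1/3.
$$
Let $k$ be an even integer, to be chosen in terms of $\kappa$, and assume $R>k$.
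In this section and the next, implied constants depend only on $\kappa$ unless
indicated, and $X$ is large in terms of $E$ and $\kappa$.

For $d$ as in (\ref{reduced}), put $Q=|d|\sqrt{N_E}/2\pi$, so that
$\log Q=\cL+O_E(1)$. Then $L(E_d,s+\frac12)=\sum\lambda(n)\chi_d(n)n^{-s}$. The
function
$$
Z(s)=Q^s\,\Gamma(1+s)L(E_d,1+s)
$$
is entire, decays rapidly in vertical strips, and satisfies $Z(-s)=wZ(s)$ with
$w=\pm1$. The disc in the Main Theorem has radius $\sigma/2$.

\begin{lem}\label{lem:formula}
Suppose that $n_d(\sigma/2)\ge R$. Then there is a smooth function $W$ on $\R$,
depending on $d$, such that
\begin{equation}\label{identity}
\sum_{n\ge1}\frac{\lambda(n)\chi_d(n)}{\sqrt n}\,W\Bigl(\log\frac Qn\Bigr)=0,
\end{equation}
and such that for $0\le j<k$,
\begin{align}
W^{(j)}(y)&\ll\sigma^ke^{2y} &&(y\le0),\label{wa}\\
W^{(j)}(y)&\ll\sigma^k(1+y)^{k-j}e^{\sigma y} &&(0\le y\le\log Q),\label{wb}\\
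\bigl(W(y)-\Gamma(1+\sigma)e^{\sigma y}\bigr)^{(j)}&\ll\sigma^je^{3\sigma y/4}
&&(0\le y\le\log Q).\label{wc}
\end{align}
\end{lem}

\begin{proof}
Let $P$ be the monic polynomial whose roots are the zeros of $Z$ in
$|s|\le\sigma/2$. Then $\deg P\ge R$ and $P(-s)=wP(s)$. Choose an even divisor
$P_1$ of $P$ of degree $k$, and put
$$
H_1(s)=\frac{P_1(\sigma)}{P_1(s)}\Bigl(\frac1{s-\sigma}+\frac w{s+\sigma}\Bigr),
\qquad
H_2(s)=\frac{P(\sigma)}{P(s)}\cdot\frac{2s}{s^2-\sigma^2}.
$$
Each $H_i$ has residue $1$ at $\sigma$ and residue $w$ at $-\sigma$, and
$H_i(-s)=-wH_i(s)$. So $Z\cdot(H_1-H_2)$ is entire and odd. Its integral over the
imaginary axis is zero, and hence so is its integral over $\re s=2$. Expanding
the $L$-series there gives (\ref{identity}) with $W=W_1-W_2$, where
$$
W_i(y)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)H_i(s)e^{sy}\,ds.
$$

The factor $\Gamma(1+s)$ is bounded for $0\le\re s\le3$. If $\rho$ is a root of
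$P$ and $|s|\ge4\sigma$, then $|\sigma-\rho|/|s-\rho|\le2\sigma/|s|\le1/2$. If
only $|s|\ge3\sigma/4$, the same ratio is $O(\sigma/|s|)$. Therefore
$$
H_1(s)\ll\frac{\sigma^k}{|s|^k|s-\sigma|}\quad(\re s\ge3\sigma/4),
\qquad
H_2(s)\ll\frac{2^{-R}\sigma^k}{|s|^{k+1}}\quad(\re s\ge4\sigma).
$$
Also $2^{-R}e^{4\sigma y}\le1$ for $y\le\log Q$, because $6\log2>4.1$.

Differentiate under the integral sign. The line $\re s=2$ gives (\ref{wa}). For
(\ref{wb}), use the line $\re s=\sigma+1/(1+y)$ for $W_1$ and the line
$\re s=4\sigma+1/(1+y)$ for $W_2$. Both integrands are then
$$
\ll\sigma^ke^{\sigma y}\max\bigl(1/(1+y),|\im s|\bigr)^{j-k-1}.
$$
For (\ref{wc}), move $W_1$ across the pole at $\sigma$ to $\re s=3\sigma/4$, and
move $W_2$ to $\re s=4\sigma$. The integrands are
$\ll\sigma^ke^{3\sigma y/4}\max(\sigma,|\im s|)^{j-k-1}$.
\end{proof}

\section{Moments of analytic rank}\label{sec:moments}

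We need two mean value estimates. For a smooth, compactly supported function
$\Phi$ on $[0,\infty)^2$, put
$$
\cB_d(\Phi)=\sum_{n,m\ge1}\frac{\lambda(n)\mu_E(m)\chi_d(nm)}{\sqrt{nm}}\,
\Phi\Bigl(\frac{\log n}{\cL},\frac{\log m}{\cL}\Bigr).
$$
Let $\|\Phi\|_B$ be the largest supremum of a partial derivative of order at most
$B$.

\begin{prop}\label{prop:mollified}
There are an absolute constant $0<\theta\le1/4$ and an integer $B=B(\kappa)\ge1$
with the following property. For $\cL^{-1/2}\le\eta\le1/2$, let $\cB_\eta^*(d)$ be
the supremum of $|\cB_d(\Phi)|$ over all $\Phi$ supported in
$[0,1-\eta]\times[0,\theta\eta]$ with $\|\Phi\|_B\le1$. Then
$$
\sum_{d\in\cS}\cB_\eta^*(d)^2\ll\eta^{-B}V.
$$
\end{prop}

The point of Proposition \ref{prop:mollified} is that no power of $\log X$ is
lost. The second estimate may lose such a power. For a Dirichlet character $\psi$
and a square-free integer $h$, let $L(s,\psi,h)$ be the analytic continuation of
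$\sum\lambda(n)\psi(n)\chi_h(n)n^{-s}$. A sum $\sum^\flat$ runs over square-free
integers.

\begin{prop}\label{prop:second}
There are an absolute integer $A\ge4$ and a constant $\cM=\cM(E)$ such that
\begin{equation}\label{second}
\sumf_{|h|\le K}|L(s,\psi,h)|^2
\le\cM K\bigl(q(1+|\im s|)\log(3+K)\bigr)^A
\end{equation}
whenever $K>0$, $8N_E\mid q$, $\psi$ is a character modulo $q$, and
$1/2\le\re s\le2$.
\end{prop}

We prove these in \S\S\ref{sec:poisson}--\ref{sec:prop}. Granting them, we deduce
the Main Theorem. Set
$$
k=6B+2A+2\kappa+2,\qquad \Delta=e^{-\theta u/5},\qquad Y=e^{\theta u/20}.
$$
Fix a smooth $\phi:\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on
$[1,\infty)$. Let $\eta_i=2^{-i}$ for $1\le i\le I$, where $I$ is the largest
integer with $\eta_I\ge\cL^{-1/2}$.

\step{I} Call $d\in\cS$ \textit{good} if
\begin{equation}\label{good}
\cB_{\eta_i}^*(d)\le Y\eta_i^{-B}\quad(1\le i\le I),
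\qquad
\int_\R\frac{|L(E_d,1+it)|}{(1+|t|)^A}\,dt\le Y\cL^{A+\kappa}.
\end{equation}
By Proposition \ref{prop:mollified}, the first condition fails for
$\ll Y^{-2}V\sum_i\eta_i^B\ll Y^{-2}V$ values of $d$. Apply (\ref{second}) to the
principal character modulo $8N_E$, and restore the missing Euler factors. By
Cauchy's inequality, the squares of the integrals in (\ref{good}) have sum
$O_E(X\cL^A)$. So for large $X$ the second condition fails for at most $Y^{-2}V$
values of $d$.

Now $Y^{-2}=e^{-\theta R/60}$. The Main Theorem, with $c=\theta/60$, will follow
once we show that $n_d(\sigma/2)<R$ for good $d$. Suppose instead that $d$ is good
and $n_d(\sigma/2)\ge R$, and let $W$ be as in Lemma \ref{lem:formula}.

\step{II} We attach a short sum and a mollifier to each scale. Put
$$
u_i=\frac{u+10B(i-1)/\theta}{2\eta_i},\qquad
f_i(x)=e^{-u_ix}\phi\Bigl(\frac{x}{\theta\eta_i}\Bigr),
$$
$$
L_i=\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}f_i\Bigl(\frac{\log n}\cL\Bigr),
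\qquad
M_i=\sum_m\frac{\mu_E(m)\chi_d(m)}{\sqrt m}f_i\Bigl(\frac{\log m}\cL\Bigr).
$$
Note that $u_1=u$, and that $\|f_i\|_B\ll u_i^B\ll u^B\eta_i^{-2B}$ on
$[0,\infty)$.

Since $\mu_E$ is inverse to $\lambda$, the value of $\cB_d$ at the function
$f_i(x+x')$ is $1$. So $L_iM_i-1=\cB_d(\Phi_i)$, where
$\Phi_i=f_i(x)f_i(x')-f_i(x+x')$. This function is supported in
$[0,\theta\eta_i]^2$ and vanishes for $x+x'\le\theta\eta_i/2$. Hence
$$
\|\Phi_i\|_B\ll u_i^Be^{-\theta\eta_iu_i/2}
\ll\eta_i^{-B}e^{-2\theta\eta_iu_i/5}
=\eta_i^{-B}\Delta e^{-2B(i-1)}\ll\Delta\eta_i^B.
$$
By (\ref{good}), $L_iM_i=1+O(\Delta Y)$. As $R$ is large, this gives the first of
the bounds
\begin{equation}\label{short}
|L_iM_i|\ge1/2,\qquad L_iM_1\ll Yu^B\eta_i^{-2B}.
\end{equation}
The second is (\ref{good}) at the scale $\eta_1$, applied to $f_i(x)f_1(x')$.

\step{III} For $x\ge0$, write $y=\log Q-x\cL$ and
$$
U(x)=Q^{-\sigma}W(y)-\Gamma(1+\sigma)f_1(x).
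$$
We have $Q^{-\sigma}e^{\sigma y}=e^{-ux}$. This equals $f_1(x)$ for
$x\le\theta/4$, while $f_1(x)=0$ for $x\ge\theta/2$. Use (\ref{wc}) when
$x\le\theta/2$, and (\ref{wa}) or (\ref{wb}) otherwise. For $j<k$ we get
\begin{equation}\label{ubound}
U^{(j)}(x)\ll\Delta\Bigl(\frac{1+y}{\cL}\Bigr)^{k-j}\quad(y\ge0),
\qquad
U^{(j)}(x)\ll\Delta\cL^{j-k}e^{2y}\quad(y\le0).
\end{equation}
Here we have used $u^ke^{-\theta u/4}\ll\Delta$.

Put $\omega_0=0$ and $\omega_i(x)=1-\phi((1-x)/2\eta_i)$. Decompose $U$ into the
pieces
$$
U_i=(\omega_i-\omega_{i-1})U\quad(1\le i\le I),\qquad U_\infty=(1-\omega_I)U,
$$
and let $T_i=\sum\lambda(n)\chi_d(n)n^{-1/2}U_i(\log n/\cL)$. Multiplying
(\ref{identity}) by $Q^{-\sigma}M_1$ gives
\begin{equation}\label{split}
\Gamma(1+\sigma)L_1M_1=-\sum_{i=1}^IT_iM_1-T_\infty M_1.
\end{equation}

For $i\le I$ the function $U_i$ is supported in $\eta_i\le1-x\le4\eta_i$, where
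$0\le y\ll\eta_i\cL$. So $\|U_i\|_B\ll\Delta\eta_i^{k-B}$. Applying (\ref{good})
to $U_i(x)f_i(x')$ gives $T_iM_i\ll\Delta Yu^B\eta_i^{k-4B}$. By (\ref{short}),
\begin{equation}\label{pieces}
T_iM_1=\frac{(T_iM_i)(L_iM_1)}{L_iM_i}\ll\Delta Y^2u^{2B}\eta_i^{k-6B}.
\end{equation}

For the last piece put $g(v)=U_\infty(v/\cL)$, extended by zero to $v<0$. It is
supported where $y=\log Q-v\le5\sqrt\cL$. By (\ref{ubound}), its derivatives of
order at most $A$ are $\ll\Delta\cL^{-k/2}\min(1,e^{2y})$. Let
$\tilde g(s)=\int g(v)e^{sv}\,dv$. Mellin inversion on $\re s=1$, followed by a
shift to $\re s=0$, gives
$$
T_\infty=\frac1{2\pi}\int_\R\tilde g(it)L(E_d,1+it)\,dt
\ll\Delta\cL^{(1-k)/2}\cdot Y\cL^{A+\kappa}.
$$
Also $M_1$ is the value of $\cB_d$ at $\phi(2\cL x)f_1(x')$, so $M_1\ll Y\cL^B$.
By the choice of $k$, we have $T_\infty M_1\ll\Delta Y^2$.

Together with (\ref{pieces}), this shows that the right side of (\ref{split}) is
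$$
\ll\Delta Y^2u^{2B}=u^{2B}e^{-\theta u/10}.
$$
The left side has modulus at least $\Gamma(1+\sigma)/2>1/3$. This is a
contradiction when $R=6u$ is large in terms of $\kappa$. So the Main Theorem
follows from the two Propositions.

\section{Proof of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
The analytic rank is $O(\log N_{E_D})$ unconditionally
\cite[Proposition 5.7]{ik}. So for large $X$ we have $\ran(E_D)\le C'\log X$ for
all $|D|\le X$, with $C'\ge1$ absolute. For $1\le r\le C'\log X$, apply the Main
Theorem with $R=\max(1,r/C')$. The number of $D\in\cS$ with $\ran(E_D)\ge r$ is
$\ll_\kappa e^{-cr/C'}V$. Take $c_1=c/2C'$ and sum over $r$. The second assertion
follows from $(c_1r)^m\le m!\,e^{c_1r}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
The terms with $|D|\le2\sqrt X$ contribute $O(X^{(1+c)/2})$, which is negligible.
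For the primes take $\Omega_p=\{0\}$, so that $\kappa=1$ and $V\ll X/\log X$. For
(i) take $\Omega_p=\{a\}$; a positive proportion of the numbers $p+a$ are
square-free \cite{mirsky}. For (ii) take $\Omega_p=\{0\}$ if $p\equiv3\pmod4$,
and $\Omega_p=\emptyset$ otherwise. Both $V$ and the size of the family then have
order $X/\sqrt{\log X}$.

For (iii), with $l$ prime factors, put $z=1/\log\log X$. Independently for each
$p\le X^{1/2l}$, take $\Omega_p=\{0\}$ with probability $1-z$. Let all other
$\Omega_p$ be empty. A member of the family with $|D|>\sqrt X$ lies in $\cS$ with
probability at least $z^{l-1}$. The expectation of $V$ is $O_l(X/\log X)$. Taking
expectations in Corollary \ref{cor:moments} bounds the sum over the family by
$O_l(X(\log\log X)^{l-1}/\log X)$, which is the order of the size of the family.

The final assertion is Markov's inequality.
\end{proof}

For Corollary \ref{cor:density}, Cauchy's inequality and the boundedness of the
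$2m$-th moment show that the twists with $\ran\ge2$ contribute $o(1)$ to the
mean. For the other twists, $\ran^m$ is $1$ or $0$ according as the root number
is $-1$ or $+1$. Corollary \ref{cor:zeros} follows by taking $R=j$ in the Main
Theorem and summing over $j\ge J$.

\section{Poisson summation}\label{sec:poisson}

Fix a function $F\ge0$ with $F\ge1$ on $[-1,1]$ whose Fourier transform $\hat F$
is smooth and supported in $[-1,1]$. Call a smooth function $G$ a \textit{bump}
if it is supported in $[1,4]$ and $G^{(j)}\ll_j1$ for all $j$. We consider sums
\begin{equation}\label{dyadic}
S_i(d)=\sum_n\frac{\lambda(n)\psi_i(n)\chi_d(n)}{n^{1/2+it_i}}\,
G_i\Bigl(\frac n{N_i}\Bigr)\qquad(i=1,2),
\end{equation}
where the $G_i$ are bumps and the $\psi_i$ are Dirichlet characters, possibly of
modulus $1$. Write $\Av$ for the mean of a periodic function of $d\in\Z$.

The next Lemma is used twice: to prove (\ref{second}) by induction, and then to
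prove Proposition \ref{prop:mollified}. For this reason $A$ and $\cM$ are
arbitrary in its statement.

\begin{lem}\label{lem:poisson}
Let $q$ be a multiple of $8N_E$ and of the moduli of $\psi_1,\psi_2$. Let $\beta$
be a function on $\Z/q\Z$ with $|\beta|\le1$. Let $H\ge1$, and put
$$
T=1+\max(|t_1|,|t_2|),\qquad K_0=16qN_1N_2/H.
$$
Suppose that {\rm(\ref{second})} holds for all $K\le K_0$. Then
\begin{multline*}
\sum_{d\in\Z}F\Bigl(\frac dH\Bigr)\beta(d)S_1(d)S_2(d)
=H\hat F(0)\Av(\beta S_1S_2)\\
+O_A\Bigl(\cM q^4\sqrt{N_1N_2}\,\log^{C_0}(3+N_1N_2)
\bigl(qT\log(3+K_0)\bigr)^A\Bigr),
\end{multline*}
where $C_0\ge10$ is an absolute integer, independent of $A$.
\end{lem}

\begin{proof}
Write the variable in $S_i$ as $a_ib_i$, with $a_i\mid q^\infty$ and $(b_i,q)=1$.
Fix $a_1,a_2$, and put
$$
N_i'=N_i/a_i,\qquad K'=16qN_1'N_2'/H,\qquad \beta'(d)=\beta(d)\chi_d(a_1a_2).
$$
Then $\beta'$ has period $q$, and we may assume $N_i'\ge1/4$. With $b=b_1b_2$ and
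$e(x)=e^{2\pi ix}$, Poisson summation modulo $qb$ gives
\begin{equation}\label{poisson}
\sum_dF\Bigl(\frac dH\Bigr)\beta'(d)\Bigl(\frac db\Bigr)
=\frac H{qb}\sum_{h\in\Z}\hat F\Bigl(\frac{hH}{qb}\Bigr)\,\gamma_h(b)\,g_h(b),
\end{equation}
where
$$
\gamma_h(b)=\epsilon_b\Bigl(\frac qb\Bigr)
\sum_{r\bmod q}\beta'(r)e\Bigl(\frac{hr\bar b}q\Bigr),
\qquad
g_h(b)=\epsilon_b^{-1}\sum_{r\bmod b}\Bigl(\frac rb\Bigr)e\Bigl(\frac{hr}b\Bigr).
$$
Here $\epsilon_b$ is $1$ or $\sqrt{-1}$ according as $b\equiv1$ or $3\pmod4$. The
terms with $h=0$ give the main term. The others have $0<|h|\le K'$.

The function $\gamma_h$ depends only on $b\bmod q$ and is bounded by $q$. So it is
a combination of the characters $\psi$ modulo $q$, with coefficients bounded by
$q$. The function $g_h$ is multiplicative, and by \cite[Lemma 2.3]{sound} it has
the following properties, for odd $p$ with $p^\alpha\,\|\,h$:
\begin{itemize}
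\item $|g_h(p^j)|\le p^j$ for all $j$, and $g_h(p^j)=0$ for $j\ge\alpha+2$;
\item $g_h(p)=\chi_h(p)\sqrt p$;
\item $g_h(p^2)=-p$ if $\alpha=1$.
\end{itemize}
Consider the Euler product
$$
Z_{h,\psi}(s_1,s_2)=\sum_{b_1,b_2}
\frac{\lambda(b_1)\psi\psi_1(b_1)}{b_1^{s_1}}\,
\frac{\lambda(b_2)\psi\psi_2(b_2)}{b_2^{s_2}}\,
\frac{g_h(b_1b_2)}{\sqrt{b_1b_2}}.
$$
Write $h=h_1h_2^2$ with $h_1$ square-free, and divide $Z_{h,\psi}$ by
$L(s_1,\psi\psi_1,h_1)L(s_2,\psi\psi_2,h_1)$. Let $\re s_i\ge1/2+\delta$, with
$0<\delta\le1$. The Euler factor of the quotient at $p$ is
$1+O(p^{-1-2\delta})$ if $p\nmid h_2$, and is $O((\alpha+2)^4)$ if $p\mid h_2$.
So $Z_{h,\psi}$ continues to this region, where
\begin{equation}\label{zbound}
Z_{h,\psi}(s_1,s_2)\ll\delta^{-C_0}\tau(h_2)^{C_0}
|L(s_1,\psi\psi_1,h_1)L(s_2,\psi\psi_2,h_1)|
\end{equation}
with $C_0$ absolute. Take $\delta=1/\log(3+N_1N_2)$.

For $|h|\le K'$, all derivatives of the function
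$$
(y_1,y_2)\longmapsto\frac{G_1(y_1)G_2(y_2)}{\sqrt{y_1y_2}}\,
\hat F\Bigl(\frac{hH}{qN_1'N_2'y_1y_2}\Bigr)
$$
are bounded uniformly in $h$. Its Mellin transform therefore decays rapidly,
uniformly in $h$. Insert (\ref{poisson}) in the sum over $b_1,b_2$ and apply
Mellin inversion. The terms with $h\ne0$ contribute
$$
\ll_A\frac{H}{\sqrt{N_1'N_2'}}\sum_{\psi\bmod q}\iint_{\R^2}\sum_{0<|h|\le K'}
\frac{|Z_{h,\psi}(s_1,s_2)|\,dv_1\,dv_2}{\bigl((1+|v_1|)(1+|v_2|)\bigr)^{A+2}},
$$
where $s_j=1/2+\delta+i(t_j+v_j)$. Apply (\ref{zbound}), Cauchy's inequality in
$h_1$, and (\ref{second}) with $K=K'/h_2^2$. Since $\sum\tau(h_2)^{C_0}h_2^{-2}$
converges, we obtain
$$
\ll_A\cM q^2\sqrt{N_1'N_2'}\;\delta^{-C_0}\bigl(qT\log(3+K_0)\bigr)^A.
$$
It remains to multiply by $\tau(a_1)\tau(a_2)/\sqrt{a_1a_2}$ and sum, using
$\sum_{a\mid q^\infty}\tau(a)/a\ll q$.
\end{proof}

\section{A second moment estimate}\label{sec:second}

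We prove Proposition \ref{prop:second} with
$$
C_1=5C_0+100,\qquad A=2C_1+6.
$$
The sum in (\ref{second}) is empty for $K<1$. So let $K\ge1$, and assume
(\ref{second}) for all lengths up to $K/2$, with a constant $\cM$ still to be
chosen. Let $0<\epsilon<1$. Implied constants in this section depend only on $E$.
In particular they do not depend on $\epsilon$ or $\cM$.

Fix a bump $G$ with $\sum_NG(x/N)=1$ for $x\ge1$, where $N$ runs over
$\frac12,1,2,4,\dots$. Fix $\psi$ modulo $q$, and let $S_d(N,t)$ be the sum
(\ref{dyadic}) formed with $\psi$, $G$, $N$ and $t$. Put
$$
T=1+|t|,\qquad\Lambda=qT\log(3+K),\qquad\Xi=(1+N/K)\Lambda.
$$

\begin{lem}\label{lem:inflate}
For all $N>0$ and $t\in\R$,
$$
\sumf_{|h|\le K}|S_h(N,t)|^2
\ll K\Bigl((\Xi/\epsilon)^{C_1}+\epsilon\cM\Lambda^A\Xi^{-20}\Bigr).
$$
\end{lem}

\begin{proof}
We suppress $t$. Let $\Sigma$ be the maximum of
$\sum^\flat_{|h|\le K}|S_h(N')|^2$ over $0<N'\le N$, and fix an $N'$ that attains
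it. For a prime $p$, the sum $S_{hp^2}(N')$ consists of the terms of $S_h(N')$
with $p\nmid n$. By the Hecke relation,
$$
|S_h(N')-S_{hp^2}(N')|\le\frac2{\sqrt p}|S_h(N'/p)|+\frac1p|S_h(N'/p^2)|.
$$
If $p\ge25$, the triangle inequality in $\ell^2$ gives
$\Sigma\le4\sum^\flat_{|h|\le K}|S_{hp^2}(N')|^2$. Average this over the primes
$P<p\le2P$, where $P=(\Xi/\epsilon)^{2C_0+50}$. The integers $hp^2$ are distinct,
so
$$
\Sigma\ll\frac{\log P}P\sum_{d\in\Z}F\Bigl(\frac d{4KP^2}\Bigr)|S_d(N')|^2.
$$
Apply Lemma \ref{lem:poisson} with $\beta=1$ and $H=4KP^2$. This is allowed,
since $K_0\le4qN^2/KP^2\le K/2$. The mean of $\chi_d(n_1n_2)$ vanishes unless
$n_1n_2$ is a square, so $\Av|S_d(N')|^2\ll\log^{10}(3+N)$. As
$\log(3+N^2)\ll\Xi$ and $q^4N\le K\Xi^5$, we get
$$
\Sigma\ll KP^2\Xi^{C_0}+KP^{-1/2}\cM\,\Xi^{C_0+5}\Lambda^A.
$$
The Lemma follows from the choice of $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
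Let $h$ be square-free with $|h|\le K$. The newform attached to the twist of $E$
by $\psi\chi_h$ has conductor $\ll(qK)^2$. Its $L$-function equals
$$
L(s,\psi,h)\sum_{a\mid q^\infty}b(a)a^{-s},\qquad|b(a)|\le\tau(a),
$$
the second factor being its Euler product over $p\mid q$. In particular
$L(s,\psi,h)$ is entire. On $\re s=1/2$ the reciprocal of the second factor is
$O(q)$, and $\sum|b(a)|a^{-1/2}\ll q$.

Apply the approximate functional equation
\cite[Theorem 5.3 and Proposition 5.4]{ik} to this newform at $1/2+it$. Its two
sums have the same modulus. Separate the factor $a$ and insert the partition of
unity. On the piece of length $N$, the cutoff is a function of $n/N\in[1,4]$ whose
$j$-th derivative is $\ll_j(1+N/qKT)^{-C_1}$, uniformly in $h$ and $a$. Removing
it by Mellin inversion gives
$$
L(\tfrac12+it,\psi,h)\ll q^2\sum_N\Bigl(1+\frac N{qKT}\Bigr)^{-C_1}
\int_\R\frac{|S_h(N,t+v)|}{(1+|v|)^{A+2}}\,dv.
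$$

Take the $\ell^2$-norm in $h$, and use Minkowski's inequality and Lemma
\ref{lem:inflate}. Replacing $t$ by $t+v$ increases the bound of that Lemma by at
most a factor $(1+|v|)^A$. Moreover
$$
q^2\sum_N\Bigl(1+\frac N{qKT}\Bigr)^{-C_1}\Xi^{C_1/2}\ll\Lambda^{C_1+3}
=\Lambda^{A/2},
\qquad
q^2\sum_N\Xi^{-10}\ll1.
$$
So on the line $\re s=1/2$,
\begin{equation}\label{close}
\sumf_{|h|\le K}|L(s,\psi,h)|^2\le C_E(\epsilon^{-C_1}+\epsilon\cM)K\Lambda^A,
\end{equation}
with $C_E\ge1$ depending only on $E$. On $\re s=2$ the left side is $O(K)$. Apply
the Phragm\'en--Lindel\"of principle to
$(s+1)^{-A/2}\sum^\flat_hc_hL(s,\psi,h)$, for each unit vector $(c_h)$. After
enlarging $C_E$, this extends (\ref{close}) to $1/2\le\re s\le2$.

Finally choose $\epsilon=1/2C_E$ and $\cM=2C_E\epsilon^{-C_1}$. These do not
depend on $K$, and (\ref{close}) becomes (\ref{second}).
\end{proof}

\section{Proof of Proposition \ref{prop:mollified}}\label{sec:prop}

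Take $\theta=1/(32(A+5))$. Implied constants again depend only on $\kappa$ unless
indicated.

\step{I} We remove the supremum over $\Phi$. Put
$$
\phi_1(x)=1-\phi\Bigl(\frac{1-x}\eta\Bigr),\qquad
\phi_2(x)=\phi\Bigl(\frac x{2\theta\eta}\Bigr).
$$
These vanish for $x\ge1-\eta/2$ and for $x\ge2\theta\eta$ respectively, and
$\phi_1(x)\phi_2(x')=1$ on the support of $\Phi$. Extend $\Phi$ across the two
axes, by the usual higher-order reflection, to a $C^B$ function with bounded
support and bounded $C^B$-norm. Its Fourier transform is $\ll(1+|\xi|)^{-B}$. For
$B\ge3$, Fourier inversion and Cauchy's inequality give
$$
\cB_\eta^*(d)^2\ll\int_{\R^2}\frac{|S_\xi(d)M_\xi(d)|^2}{(1+|\xi|)^B}\,d\xi,
$$
where
$$
S_\xi(d)=\sum_n\frac{\lambda(n)\chi_d(n)}{n^{1/2+i\xi_1/\cL}}\,
\phi_1\Bigl(\frac{\log n}\cL\Bigr),\qquad
M_\xi(d)=\sum_m\frac{\mu_E(m)\chi_d(m)}{m^{1/2+i\xi_2/\cL}}\,
\phi_2\Bigl(\frac{\log m}\cL\Bigr).
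$$
It therefore suffices to find an integer $C_2=C_2(\kappa)$ with
\begin{equation}\label{goal}
\sum_{d\in\cS}|S_\xi(d)M_\xi(d)|^2\ll\Bigl(\frac{1+|\xi|}\eta\Bigr)^{C_2}V,
\end{equation}
and then to take $B=C_2+3$.

\step{II} We replace $\cS$ by a sieve weight adapted to $\eta$. Set
$\Omega_p=\emptyset$ for $p>\sqrt X$. For square-free $l$, let $1_l(d)$ be $1$ if
$d\bmod p\in\Omega_p$ for all $p\mid l$, and $0$ otherwise. The function
$$
\nu(d)=\Bigl(\sum_l\mu(l)1_l(d)\,\phi_2\Bigl(\frac{\log l}\cL\Bigr)\Bigr)^2
$$
is non-negative and equals $1$ on $\cS$. So the left side of (\ref{goal}) is at
most
\begin{equation}\label{majorant}
\sum_{d\in\Z}F(d/X)\,\nu(d)|M_\xi(d)|^2|S_\xi(d)|^2.
\end{equation}

Now $\nu|M_\xi|^2$ is a combination, with bounded coefficients, of at most
$X^{8\theta\eta}$ functions
$$
\beta(d)=1_{l_1}(d)1_{l_2}(d)\chi_d(m_1m_2).
$$
Each has period $q=8N_El_1l_2m_1m_2\le8N_EX^{8\theta\eta}$. Since $\eta\cL\ge1$,
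the partition of unity splits $S_\xi$ into $O(\cL)$ sums of the form
(\ref{dyadic}), each with $N\le X^{1-\eta/2}$. By Lemma \ref{lem:poisson} and
Proposition \ref{prop:second}, the sum (\ref{majorant}) equals
$$
X\hat F(0)\Av\bigl(\nu|M_\xi S_\xi|^2\bigr)
+O_E\Bigl(X^{1-\eta/2+8\theta\eta(A+5)}\cL^{A+C_0+2}(1+|\xi|)^A\Bigr).
$$
The exponent of $X$ in the error term is $1-\eta/4$, and
$X^{-\eta/4}\le e^{-\sqrt\cL/4}$. So for large $X$ the error is at most
$(1+|\xi|)^AV$.

\step{III} It remains to bound the mean value. It is a sum over six variables
$n_1,n_2,m_1,m_2,l_1,l_2$. Each variable carries a weight of the form
$\phi_j(x)e^{i\xi'x}$ with $|\xi'|\le|\xi|$, where $x\ge0$ is the logarithm of the
variable divided by $\cL$. Multiply such a weight by $e^x\phi(-x)$ and apply
Fourier inversion. For $x\ge0$ this writes it as
\begin{equation}\label{fourier}
\int_\R f(v)e^{-(1+iv)x}\,dv,\qquad\text{with}\qquad
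\int_\R|f(v)|(1+|v|)^j\,dv\ll_j\Bigl(\frac{1+|\xi|}\eta\Bigr)^{j+2}.
\end{equation}

Put $z_j=(1+iv_j)/\cL$ for $1\le j\le6$. By the Chinese remainder theorem,
$\Av(\nu|M_\xi S_\xi|^2)$ is the integral of $\prod_pF_p$ against six such
functions $f$. Here
$$
F_p=\Av\Bigl[\bigl(1-1_p(d)p^{-z_5}\bigr)\bigl(1-1_p(d)p^{-z_6}\bigr)\,
\frac{\ell_p(z_3)\ell_p(z_4)}{\ell_p(z_1)\ell_p(z_2)}\Bigr],
$$
and
$$
\ell_p(z)=\sum_{j\ge0}\frac{\mu_E(p^j)\chi_d(p)^j}{p^{j(1/2+z)}}
=\Bigl(1-\frac{\alpha_p\chi_d(p)}{p^{1/2+z}}\Bigr)
\Bigl(1-\frac{\alpha'_p\chi_d(p)}{p^{1/2+z}}\Bigr),
\qquad|\alpha_p|,|\alpha_p'|\le1.
$$

For $p>\sqrt X$ we have $1_p=0$, and the terms of odd degree in $\chi_d(p)$ have
mean zero. So $F_p=1+O(p^{-1-2/\cL})$, and this remains true if the averaged
terms are taken in absolute value. That justifies the interchange of sums and
integrals. It also shows that these primes contribute a bounded factor.

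For $p\le\sqrt X$, put $v^*=2+\max|v_j|$ and $\delta_p=\min(1,v^*\log p/\cL)$.
Then $p^{-z_j}=1+O(\delta_p)$ for each $j$. Hence
\begin{gather*}
\bigl(1-1_p(d)p^{-z_5}\bigr)\bigl(1-1_p(d)p^{-z_6}\bigr)
=1-1_p(d)+O\bigl(\delta_p1_p(d)\bigr),\\
\frac{\ell_p(z_3)\ell_p(z_4)}{\ell_p(z_1)\ell_p(z_2)}
=1+c_p\chi_d(p)+O(\delta_p/p),
\end{gather*}
where $c_p\ll\delta_p/\sqrt p$ does not depend on $d$. Since $\Av\chi_d(p)=0$ and
$\Av1_p=|\Omega_p|/p\le\min(\kappa/p,1/2)$, we obtain
$$
F_p=\Bigl(1-\frac{|\Omega_p|}p\Bigr)\Bigl(1+O\Bigl(\frac{\delta_p}p\Bigr)\Bigr).
$$
Mertens' estimates give $\sum_{p\le\sqrt X}\delta_p/p\ll\log v^*$. Therefore
$$
\prod_pF_p\ll(v^*)^{O_\kappa(1)}\,V/X,
$$
with constants independent of $E$. Integrating with the help of (\ref{fourier})
gives (\ref{goal}). This proves Proposition \ref{prop:mollified}, and with it the
Main Theorem. \qed

\end{document}
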